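\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\newtheorem{theorem}{Theorem}\newtheorem{lemma}{Lemma}\newtheorem{definition}{Definition}
\newcommand{\La}{\Lambda}\newcommand{\eps}{\epsilon}
\newcommand{\R}{{\mathbb R}}\newcommand{\Z}{{\mathbb Z}}\newcommand{\N}{{\mathbb N}}\newcommand{\T}{{\mathbb T}}

\begin{document}

\title{Discrete Uniqueness Sets, Quasi-Periodic Spectral Gaps\\ and Tur\'an's Lemma in Several Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Olevskii and Ulanovskii proved that continuous functions whose spectrum $S$ has periodic gaps are determined by their values on a uniformly discrete set. We find which spectra admit any discrete uniqueness set, and how many points it must have. Up to an arbitrarily small enlargement of $S$, such a set exists if and only if $S$ has quasi-periodic gaps. For almost periodic spectra $\{\varphi\leq c\}$, apart from countably many levels $c$, the least order of growth of a uniqueness set is an integer: the least number of frequencies needed to describe a family of gaps.

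The proof rests on a sharp form of Tur\'an's lemma in several variables. If an open set $U\subset\T^d$ meets every coset of every subtorus of codimension less than $n$, then $\sup_{\T^d}|P|\leq\exp(CN^{1/n})\sup_U|P|$ for all trigonometric polynomials with $N$ terms.
\end{abstract}

\section{Introduction}

\noindent{\bf Function Spaces}. The spectrum of a function $f$ is the support of its distributional Fourier transform
$$
\hat f(t)=\int_\R e^{-2\pi itx}f(x)\,dx .
$$
Following \cite{ou}, we consider three spaces of continuous functions with spectrum in a set $S\subset\R$. The space $X_S$ consists of the functions of at most polynomial growth, and $Y_S$ of those for which $(1+x^2)f(x)$ is bounded. The Sobolev space $W_S^{(\alpha)}$, $\alpha>1/2$, is defined by the condition $(1+|t|)^\alpha\hat f\in L^2(\R)$. The last two spaces lie in $X_S$.

\medskip
\noindent{\bf Discrete Sets}. A set $\La\subset\R$ is {\it discrete} if its counting function
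$$
N_\La(r):=\mbox{Card}\,(\La\cap[-r,r])
$$
is finite for every $r$. It is {\it uniformly discrete} (u.d.) if the distances between its points are bounded away from zero. It is a {\it uniqueness set} for a space if no non-trivial function in the space vanishes on $\La$.

\medskip
\noindent{\bf Uniqueness Problem}. In \cite{ou} it is asked which spaces possess u.d. uniqueness sets. This is the case of linear growth in the following

\medskip\noindent{\bf Problem}. {\it For which spectra does a discrete uniqueness set exist? How slowly can its counting function grow?}

\medskip
We show that both answers are given by one arithmetic characteristic of $S$, which we call its rank. After recalling earlier work in Sec.~2, we state the results in Sec.~3. Uniqueness sets are constructed in Sec.~4. The main difficulty is to show that they cannot be much sparser. For this we prove a Tur\'an-type inequality on the torus in Sec.~5--6, and apply it in Sec.~7.

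For a vector $k$, we denote by $|k|$ the maximum norm, and for a finite set $\Gamma$, by $|\Gamma|$ its cardinality. An exponential polynomial is a finite sum $\sum c_\lambda e^{2\pi i\lambda t}$ with real frequencies $\lambda$.

\section{Spectra of Finite Measure and Periodic Gaps}

\noindent{\bf Finite Measure}. When $S$ is an interval, the critical size of a uniqueness set is given by the Beurling--Malliavin theorem \cite{BM}. For disconnected spectra arithmetic enters: Landau \cite{L} found perturbations of $\Z$ which are uniqueness sets for spectra of arbitrarily large measure. The $L^2$-functions with spectrum in a given set of finite measure always have a u.d. uniqueness set, see \cite{book}, Lec.~10. Bertolini, Florit-Simon, Liehr and Taylor \cite{bflt} recently constructed one set of density one which serves all spectra of measure less than one.

\medskip
\noindent{\bf Periodic Gaps}. Spectra of infinite measure were studied in \cite{ou}. If $S$ misses a periodic set of positive measure, then $W_S^{(\alpha)}$ and $Y_S$ have u.d. uniqueness sets. If $S$ misses a periodic family of intervals, so does $X_S$. The restriction $\alpha>1/2$ is sharp \cite{bflt}.

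\medskip
\noindent{\bf Random Gaps}. Let
\begin{equation}\label{rand}
S=\bigcup_{j=1}^\infty[\gamma_j,\gamma_j+1],
\end{equation}
where the differences $\gamma_{j+1}-\gamma_j$ are independent and uniformly distributed on $[3,4]$. Then almost surely $W_S^{(\alpha)}$ has no u.d. uniqueness set \cite{ou}. The proof uses the separation of the points, and does not apply to sets of faster than linear growth.

\section{Quasi-Periodic Spectral Gaps}

\subsection{Rank of a Spectrum}

Call $\theta\in\R^n$ {\it independent} if its coordinates are linearly independent over $\mathbb Q$. We regard $\theta t$, $t\in\R$, as a point of $\T^n=\R^n/\Z^n$. By Kronecker's theorem, these points are dense in $\T^n$.

\begin{definition}
A set $S\subset\R$ has quasi-periodic gaps with $n$ frequencies if $\theta S$ is not dense in $\T^n$, for some independent $\theta\in\R^n$. The least such $n\geq1$ is the rank of $S$. If there is none, the rank is infinite.
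\end{definition}

So $S$ has rank one exactly when it misses a periodic family of intervals. In general, $S$ misses the intersection of $n$ such families, with periods $1/|\theta_1|,\dots,1/|\theta_n|$.

By a {\it Bohr set} we mean a set
$$
B(\theta,\eps):=\{t\in\R:\ \mbox{dist}(\theta_jt,\Z)<\eps,\ j=1,\dots,d\},
$$
where $\theta\in\R^d$ is independent, $d\in\N$ and $\eps>0$. If $S$ has finite rank, then $S+[-\eps,\eps]$ and $S+B(\theta,\eps)$ have the same rank, for a suitable $\theta$ and all small $\eps$.

\subsection{Existence of Discrete Uniqueness Sets}

\begin{theorem}\label{t1}
{\rm (i)} If $S$ has finite rank $n$, then $X_S$ has a uniqueness set $\La$ with $N_\La(r)=O(r^n)$.

{\rm (ii)} If $S$ has infinite rank and $\eps>0$, then no discrete set is a uniqueness set for $Y_{S+[-\eps,\eps]}$.
\end{theorem}

The enlargement in (ii) is necessary. A set of finite measure containing $\{\sqrt j: j\in\N\}$ has infinite rank, yet it admits a u.d. uniqueness set for $Y_S$.

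For the random spectrum (\ref{rand}), part (ii) shows that almost surely $Y_S$ has no discrete uniqueness set, however dense. Indeed, almost surely $\bigcup[\gamma_j+1/4,\gamma_j+3/4]$ contains arbitrarily long progressions with every difference $q\in(3,4)$. Given $\theta$, one can choose $q$ so that the rotation of $\T^n$ by $q\theta$ is minimal. Hence this set has infinite rank.

\subsection{Growth of Uniqueness Sets}

The exponent $n$ in Theorem \ref{t1} cannot be lowered for any $S$, if uniqueness is to survive the addition of a Bohr set to the spectrum. For Sobolev spaces we use the condition
\begin{equation}\label{dio}
\log|k\cdot\theta|=o(|k|),\quad k\in\Z^d,\ |k|\to\infty,
\end{equation}
which holds for almost all $\theta$, and for all independent $\theta$ with algebraic coordinates.

\begin{theorem}\label{t2}
Let $S\neq\emptyset$ have rank at least $n$, and let $B=B(\theta,\eps)$ be any Bohr set. If
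\begin{equation}\label{sparse}
N_\La(r)=O\big(r^n/\log^s r\big)\quad\mbox{for some } s>n,
\end{equation}
then $\La$ is not a uniqueness set for $Y_{S+B}$. If $\theta$ satisfies (\ref{dio}), the same holds for every $W^{(\alpha)}_{S+B}$.
\end{theorem}

No separation of the points of $\La$ is assumed here. For almost periodic spectra no enlargement is needed:

\begin{theorem}\label{t3}
Let $\varphi$ be a real Bohr almost periodic function, and
$$
S=\{t\in\R:\varphi(t)\leq c\},\quad \inf\varphi<c<\sup\varphi .
$$
Then the rank $n=n(c)$ of $S$ is finite and non-decreasing in $c$. Unless $c$ is one of its jump points, both $X_S$ and $Y_S$ have a uniqueness set with $N_\La(r)=O(r^n)$, and have none satisfying (\ref{sparse}). The same holds for $W_S^{(\alpha)}$ if $\varphi(t)=\Phi(\theta t)$, where $\Phi\in C(\T^d)$ and $\theta$ satisfies (\ref{dio}).
\end{theorem}

Thus the least order of growth is an integer. In particular, it jumps from $1$ to at least $2$ when the periodic gaps disappear.

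\medskip\noindent{\bf Example}. Let $\theta\in\R^n$ be independent, $0<\delta<1$, and
$$
S=\bigcup_{j=1}^n\theta_j^{-1}\big([0,1-\delta]+\Z\big).
$$
Each of the $n$ periodic sets in this union admits a u.d. uniqueness set. For their union, the least order of growth of a uniqueness set for $X_S$ or $Y_S$ is exactly $n$, see Sec.~7.3.

\subsection{Tur\'an's Lemma in Several Variables}

Tur\'an's lemma \cite{T} states that $\sup_\T|P|\leq e^{CN}\sup_U|P|$ for every trigonometric polynomial with $N$ terms, where $C$ depends only on the arc $U$. Nazarov \cite{N} extended it to sets of positive measure. Fontes-Merz \cite{FM} proved a version on $\T^d$ with exponent $C(N_1+\dots+N_d)$, where $N_j$ is the number of distinct $j$-th coordinates of the frequencies. For a general set of $N$ frequencies, this is again of order $N$.

We find the true order. A subtorus is a closed connected subgroup of $\T^d$. Given $1\leq n\leq d$, we consider the following property of a subset of $\T^d$:

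\medskip
(G$_n$) The set meets every coset of every subtorus of codimension less than $n$.
\medskip

For open sets, (G$_1$) says that the set is non-empty, and (G$_d$) that it meets every straight line.

\begin{theorem}\label{t4}
Let $U\subset\T^d$ be an open set satisfying {\rm (G$_n$)}. There is a constant $C$ such that every trigonometric polynomial $P$ with at most $N$ non-zero coefficients satisfies
$$
\sup_{\T^d}|P|\leq e^{CN^{1/n}}\sup_U|P| .
$$
\end{theorem}

The exponent is sharp whenever $\overline U$ misses a coset of codimension $n$. Indeed, write this coset as $\{x: k_j\cdot(x-x_0)\in\Z,\ j\leq n\}$. The polynomial $\prod_j\cos^{2m}\pi k_j\cdot(x-x_0)$ has $(2m+1)^n$ terms, equals $1$ at $x_0$, and is at most $e^{-cm}$ on $U$.

\section{Construction of Uniqueness Sets}

We use the scheme of \cite{ou}, in which distant blocks of a group are shifted by the terms of a dense sequence. The next lemma controls the size of the blocks.

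\begin{lemma}\label{appr}
Let $\theta\in\R^n$ be independent and let $K\neq\T^n$ be compact. There are trigonometric polynomials $P_m$, $m\in\N$, with frequencies in
$\{k\in\Z^n: k\cdot\theta\geq m,\ |k|\leq Cm\}$,
such that $1-P_m$ and each of its derivatives are $O((9/16)^m)$ on $K$.
\end{lemma}

\begin{proof}
1. The exponentials $e^{2\pi ik\cdot y}$, $k\cdot\theta\geq1$, are complete in $C(K)$. Otherwise, some non-zero measure on $K$ has Fourier coefficients vanishing for $k\cdot\theta\leq-1$. Convolving it with a suitable bump, we get a smooth function $g\neq0$ with the same property, which vanishes on an open set. Then $e^{2\pi it}g(\theta t)$ extends to a bounded analytic function in the upper half-plane and vanishes on an interval. So it vanishes identically, and $g=0$, a contradiction.

2. Fix a polynomial $P$ with frequencies in $\{k\cdot\theta\geq1\}$ such that $|P-1|\leq1/10$ on $K$. Set
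$$
q_m(z):=\sum_{j<m}\binom{2m}{j}z^j(1-z)^{2m-j},\qquad P_m:=1-q_m(P).
$$
The polynomial $1-q_m$ is divisible by $z^m$ and has degree at most $2m$, so $P_m$ has the required frequencies. For $|z-1|\leq1/8$ we have $|q_m(z)|\leq4^m(9/8)^m8^{-m}=(9/16)^m$. The bounds for derivatives follow from Cauchy's inequalities.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1} (i)]
Take $\theta\in\R^n$ as in the definition of rank. Choose $\chi\in C^\infty(\T^n)$ equal to $1$ near $\overline{\theta S}$, with support $K\neq\T^n$, and apply Lemma \ref{appr}. Fix a sequence $x_j$ dense in $\R$ with $|x_j|\leq j$, and set
$$
\La:=\bigcup_{j=1}^\infty\{x_j+k\cdot\theta:\ \hat P_{2^j}(k)\neq0\}.
$$
The $j$-th block has $O(2^{jn})$ points and lies in $[2^j-j,\infty)$. Hence $N_\La(r)=O(r^n)$.

Let $f\in X_S$, $|f(x)|\leq C(1+|x|)^l$. For $G\in C^\infty(\T^n)$, the function $\sum_k\hat G(k)f(x+k\cdot\theta)$ has Fourier transform $G(\theta t)\hat f(t)$. This is zero for $G=(1-\chi)(1-P_m)$. Therefore, with $G_m:=\chi(1-P_m)$,
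$$
\Big|f(x)-\sum_k\hat P_m(k)f(x+k\cdot\theta)\Big|=\Big|\sum_k\hat G_m(k)f(x+k\cdot\theta)\Big|\leq C(1+|x|)^l(9/16)^m .
$$
If $f|_\La=0$, we take $x=x_j$, $m=2^j$ and get $f(x_j)\to0$. Every real number is the limit of a subsequence of $x_j$, so $f=0$.
\end{proof}

\section{Polynomials Vanishing at Lattice Points}

To prove Theorem \ref{t4}, we will remove frequencies of $P$ by differential operators of low order. Their symbols are constructed in this section. As in transcendence theory, integrality supplies the lower bounds. Reduction modulo a prime is used in the spirit of the determinant method \cite{HB}, and Lemma \ref{sep}~(i) below is an analogue, with control of coefficients, of the closure bound of Nie and Wang \cite{NW}.

Let $Q_R:=\Z^d\cap[-R,R]^d$. For an algebraic polynomial $h(k)=\sum h_\nu(k/R)^\nu$, set $\|h\|:=\sum|h_\nu|$. This norm is submultiplicative, and $|h|\leq\|h\|$ on $Q_R$.

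\begin{definition}
A point $k\in Q_R$ is $T$-separated from a set $\Gamma\subset Q_R$ if there is a polynomial $h$ with
$$
\deg h\leq T,\quad\|h\|\leq e^T,\quad h|_\Gamma=0,\quad|h(k)|\geq1 .
$$
\end{definition}

If $k$ is $T$-separated from $\Gamma$ and $T'$-separated from $\Gamma'$, then it is $(T+T')$-separated from $\Gamma\cup\Gamma'$.

\begin{lemma}\label{sep}
There is $a=a(d)$ such that the following holds whenever $2\leq A\leq R^{1/a}$ and $\Gamma\subset Q_R$.

{\rm (i)} All but at most $A^a|\Gamma|$ points of $Q_R$ are $(R/A)$-separated from $\Gamma$.

{\rm (ii)} Assume that every line parallel to a vector $u\in\Z^d$, $0<|u|\leq A^a$, contains at most $R/A^a$ points of $\Gamma$. Then all but at most $|\Gamma|/A$ points $k\in\Gamma$ are $(R/A)$-separated from $\Gamma\setminus\{k\}$.
\end{lemma}

We need two classical facts. The first is Siegel's lemma (\cite{BG}, Sec.~2.9): a system of $N$ homogeneous linear equations in $M>N$ unknowns, with integer coefficients bounded by $H\geq1$, has a non-trivial integer solution bounded by $(MH)^{N/(M-N)}$. The second is the sieve bound (\cite{MV}, Ch.~2--3): the number of pairs of primes up to $m$ with a given difference $l\geq1$ is at most $C(l/\phi(l))\,m/\log^2m$. Here $\phi$ is Euler's function, and $\sum_{l\leq m}(l/\phi(l))^2\leq Cm$.

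\begin{proof}
We may assume $\Gamma\neq\emptyset$. Set
$$
\beta:=\frac1{3A},\qquad m:=\lfloor R/A^b\rfloor,\qquad H:=(6R/m)^{dm},
$$
where $b=b(d)$ is large and $a$ is much larger than $b$. Then $m\geq A^{a-b}/2$ is large. The constants $C$ in this proof depend only on $d$.

1. Let $\mathcal P$ be the space of polynomials of degree at most $m$ in each variable. It has the basis $\prod_j\binom{k_j}{\nu_j}$, $0\leq\nu_j\leq m$, of integer-valued polynomials. Their norms are at most $H$, since $(R+\nu)^\nu/\nu!\leq(6R/\nu)^\nu\leq(6R/m)^m$ for $1\leq\nu\leq m$. Also $\dim\mathcal P\leq H$.

Denote by $\mathcal A$ the set of integer-valued $g\in\mathcal P$ such that $g|_\Gamma=0$ and $\|g\|\leq H^{4/\beta}$. We have
\begin{equation}\label{cost}
m+\log H^{4/\beta}\leq Cb\,A^{2-b}\log A\cdot\frac RA ,
\end{equation}
and the factor in front of $R/A$ tends to zero as $b\to\infty$, uniformly in $A\geq2$.

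We claim: {\it if $M$ linearly independent functionals on $\mathcal P$ vanish on $\mathcal A$, then $M<(1+\beta)|\Gamma|$.} Indeed, choose $M$ basis polynomials on which the matrix of the functionals is invertible. If $M\geq(1+\beta)|\Gamma|$, Siegel's lemma gives a non-trivial integer combination of them which vanishes on $\Gamma$, with coefficients at most $H^{2/\beta}$. It belongs to $\mathcal A$, and one of the functionals does not vanish on it.

2. Let $\Pi$ be the set of primes in $(m/4,m/2]$, so that $|\Pi|\asymp m/\log m$. Take $p\in\Pi$ and any lattice points which are pairwise incongruent modulo $p$. {\it The values and the first partial derivatives at these points are linearly independent functionals on $\mathcal P$.}

Indeed, by the Chinese remainder theorem, a polynomial in one variable over $\mathbb F_p$ of degree less than $2p$ can have arbitrary values and first derivatives on $\mathbb F_p$. Taking products, we see that the integer matrix of our functionals in the monomial basis has full row rank modulo $p$.

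3. By Steps 1 and 2, the common zeros of $\mathcal A$ in $Q_R$ occupy fewer than $2|\Gamma|$ classes modulo $p$. Each class has at most $(17A^b)^d$ points in $Q_R$. At any other point, some $g\in\mathcal A$ takes a non-zero integer value. Together with (\ref{cost}), this proves (i).

4. Now assume the hypothesis of (ii). We look for a prime modulo which few points of $\Gamma$ coincide.

Let $J\subset\Z$, $|J|\leq R/A^a$, and let $\rho(x)$ be the number of representations $x=j+p$ with $j\in J$, $p\in\Pi$. The sieve bound and the Cauchy--Schwarz inequality give
$$
\sum_x\rho(x)^2\leq|J||\Pi|+\frac{C|\Pi|^2}{m}\sum_{\substack{j,j'\in J\\0<j-j'\leq m}}\frac{j-j'}{\phi(j-j')}
\leq|J||\Pi|^2\Big(\frac1{|\Pi|}+C\sqrt{|J|/m}\Big).
$$
The last bracket is at most $CA^{(b-a)/2}$. Hence
$$
\frac1{|\Pi|}\sum_{p\in\Pi}|J\cap(J+p)|=\frac1{|\Pi|}\sum_{x\in J}\rho(x)\leq CA^{(b-a)/4}|J| .
$$
Two points of $\Gamma$ congruent modulo $p$ differ by $pu$, where $0<|u|\leq16A^b$. For each such $u$, apply the last estimate to the intersections of $\Gamma$ with the progressions $k+\Z u$. The number of congruent pairs, averaged over $p$, is then at most
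$$
CA^{bd+(b-a)/4}|\Gamma|\leq\beta|\Gamma| .
$$
So there are $p\in\Pi$ and $\Gamma_0\subset\Gamma$, $|\Gamma_0|\geq(1-\beta)|\Gamma|$, such that the points of $\Gamma_0$ are pairwise incongruent modulo $p$.

5. Call $k\in\Gamma_0$ singular if some vector $v_k\neq0$ is orthogonal to $\nabla g(k)$ for all $g\in\mathcal A$. Consider the functionals $g(k)$ for $k\in\Gamma_0$, and $v_k\cdot\nabla g(k)$ for singular $k$. They are independent by Step 2, and they vanish on $\mathcal A$. By Step 1, fewer than $2\beta|\Gamma|$ points are singular. Thus for all but $|\Gamma|/A$ points $k^0\in\Gamma$ there are $g_1,\dots,g_d\in\mathcal A$ with independent gradients at $k^0$.

6. Fix such a point. Telescoping each monomial, write
$$
g_i(k)=\sum_{j=1}^dg_{ij}(k)\,\frac{k_j-k_j^0}{R},\qquad g_{ij}\in\mathcal P,\quad\|g_{ij}\|\leq m\|g_i\| .
$$
Let $D\leq4^m$ be the least common multiple of $1,\dots,m$, and consider the B\'ezout determinant $h:=D^d\det(g_{ij})$. At a point $k\in\Gamma\setminus\{k^0\}$, the matrix $(g_{ij})$ annihilates $k-k^0$, so $h(k)=0$.

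On $\mathcal P$ we have $\partial_j=\sum_{l=1}^m(-1)^{l-1}\Delta_j^l/l$, where $\Delta_j$ is the unit difference operator. So the numbers $D\,\partial_jg_i(k^0)$ are integers, and
$$
|h(k^0)|=R^d\,|\det(D\,\partial_jg_i(k^0))|\geq1 .
$$
Finally, $\deg h$ and $\log\|h\|$ are at most $C$ times the left side of (\ref{cost}). This proves (ii).
\end{proof}

The lemma remains true when $a$ is increased. So we may use the same $a$ in all dimensions up to $d$.

\section{Proof of Theorem \ref{t4}}

\subsection{Exceptional Frequencies}

Fix a compact set $K\subset\T^d$ satisfying (G$_n$), and $R\in\N$. Write $Q=Q_R$. For a sequence $c$ on $Q$, set
$$
[c]_T:=\max_{\nu_1+\dots+\nu_d\leq T}\ \max_{x\in K}\Big|\sum_kc(k)(k/R)^\nu e^{2\pi ik\cdot x}\Big| .
$$
Given $\Gamma\subset Q$, denote by $E_T(\Gamma)$ the set of $k\in\Gamma$ for which the inequality
$$
|c(k)|\leq e^T[c]_T
$$
fails for some $c$ supported by $\Gamma$. This set increases with $\Gamma$ and decreases with $T$.

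\medskip\noindent{\bf Main Lemma}. {\it For every $\eps>0$ there is $\sigma=\sigma(\eps,d)>0$ such that $E_{\eps R}(\Gamma)=\emptyset$ whenever $\Gamma\subset Q$ and $|\Gamma|\leq\sigma R^n$.}

\medskip
We will use two rules. The first one is
\begin{equation}\label{r1}
E_{T+T'+T_0}(\Gamma)\subset E_{T'}(E_T(\Gamma)),\qquad T_0:=\log(2|Q|).
\end{equation}
Indeed, if $c$ is supported by $\Gamma$, then its restriction $c'$ to $E_T(\Gamma)$ satisfies $[c']_{T'}\leq[c]_{T'}+|Q|e^T[c]_T$. The second one is
\begin{equation}\label{r2}
k\notin E_T(\Gamma),\ \ k\mbox{ is $T'$-separated from }\Gamma'\quad\Longrightarrow\quad k\notin E_{T+T'}(\Gamma\cup\Gamma').
\end{equation}
Indeed, let $h$ be the separating polynomial. If $c$ is supported by $\Gamma\cup\Gamma'$, then $hc$ is supported by $\Gamma$, and $[hc]_T\leq e^{T'}[c]_{T+T'}$.

\subsection{Cylinders}

Let $V\subset\R^d$ be a $j$-dimensional subspace spanned by integer vectors. We say that $V$ has {\it height} at most $A$ if these vectors can be chosen with $|u|\leq A$. A {\it flat} with direction $V$ is a set $Q\cap(k+V)$, $k\in Q$. It has at most $(3R)^j$ points. A {\it $j$-cylinder} $Z$ is a union of $M$ flats with a common direction $V$. Its height is that of $V$, and its volume is $v(Z):=MR^j$. In particular, every $\Gamma\subset Q$ is a $0$-cylinder of volume $|\Gamma|$.

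Property (G$_n$) is used only through the following fact:
\begin{equation}\label{r3}
E_0(F)=\emptyset\quad\mbox{for every flat $F$ with } \dim V<n .
\end{equation}
Indeed, the modulus of a trigonometric polynomial with frequencies in $F$ is invariant under translations by $V^\perp$. These form a subtorus of codimension less than $n$. So the modulus attains its maximum on $K$, and this maximum bounds every coefficient.

\begin{lemma}\label{cyl}
There is $a_1=a_1(d)$ with the following property. Let $2\leq A\leq R^{1/a_1}$, and let $Z$ be a $j$-cylinder with direction $V$ of height at most $A$.

{\rm (i)} There is a cylinder $Z^*\supset Z$ with direction $V$ and $v(Z^*)\leq A^{a_1}v(Z)$, such that every point of $Q\setminus Z^*$ is $(R/A)$-separated from $Z$.

{\rm (ii)} Let $j<n$. Assume that for every $u\in\Z^d\setminus V$, $|u|\leq A^{a_1}$, each translate of $V+\R u$ contains at most $R/A^{a_1}$ flats of $Z$. Then $|E_{R/A}(Z)|\leq v(Z)/A$.
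\end{lemma}

\begin{proof}
The case $j=d$ is trivial. Otherwise, permute the coordinates so that $V$ is a graph over the last $j$ of them. Cramer's rule gives an integer $(d-j)\times d$ matrix $\pi$ with kernel $V$ and entries at most $j!A^j$, whose first $d-j$ columns form a non-zero multiple of the identity.

Take $b=b(d)$ with $A^b\geq d\cdot d!A^d$, and set $R':=A^bR$. Then $\pi$ maps $Q$ into the cube $Q_{R'}\subset\Z^{d-j}$. Moreover, $\|h\circ\pi\|\leq\|h\|$, the second norm being taken with respect to $R'$. The points of $\pi(Z)$ correspond to the flats of $Z$. Apply Lemma \ref{sep} to $\pi(Z)$ with the parameter $A':=3^dA^{b+1}$. Since $R'/A'\leq R/A$, part (i) follows.

The preimage of a line parallel to $u\in\Z^{d-j}$ is a translate of $V+\R(u,0)$. So, for large $a_1$, the hypothesis of (ii) allows us to use Lemma \ref{sep}~(ii). It shows that, outside some flats with at most $3^dv(Z)/A'\leq v(Z)/A$ points in total, every point of a flat $F$ of $Z$ is $(R/A)$-separated from $Z\setminus F$. It remains to use (\ref{r2}) and (\ref{r3}).
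\end{proof}

The next lemma places most exceptional frequencies on flats of higher and higher dimension, at a moderate cost in volume.

\begin{lemma}\label{ind}
For $j=0,\dots,n$ there is $b_j=b_j(d)\geq1$ such that for $2\leq A\leq R^{1/b_j}$ and every $\Gamma\subset Q$, the set $E_{R/A}(\Gamma)$ is covered by at most $|\Gamma|/A$ points together with a family of $j$-cylinders of height at most $A^{b_j}$ and total volume at most $A^{b_j}|\Gamma|$.
\end{lemma}

\begin{proof}
For $j=0$, take the cylinder $\Gamma$ itself. Assume the statement for some $j<n$. We use parameters
$$
A<A_1<A_2<A_3<A_4<A_5,\qquad A_4:=A_3^{a_1},\quad A_5:=(3A_4)^dA_2,
$$
where each of $A_1,A_2,A_3$ is a sufficiently high power of its predecessor, with exponent depending only on $d$. Taking $b_{j+1}$ large, we may assume that $R$ exceeds any fixed power of $A_5$.

1. Apply the induction hypothesis with parameter $A_1$, and merge cylinders with equal directions. We get
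$$
E_{R/A_1}(\Gamma)\subset\Sigma:=\Gamma_0\cup Z_1\cup\dots\cup Z_q,\qquad|\Gamma_0|\leq|\Gamma|/A_1,\quad\sum_i v(Z_i)\leq A_2|\Gamma| .
$$
Here the $j$-cylinders $Z_i$ have distinct directions $V_i$ of height at most $A_1^{b_j}\leq A_2$. In particular, $q\leq(3A_1^{b_j})^{dj}\leq A_2$.

Use Lemma \ref{cyl}~(i) to form $\Gamma_0^*$ with parameter $4A$, and $Z_i^*$ with parameter $A_2^2$. Then
\begin{equation}\label{e1}
|\Gamma_0^*|\leq\frac{|\Gamma|}{3A},\qquad\sum_iv(Z_i^*)\leq A_2^{2a_1+1}|\Gamma| .
\end{equation}

2. For $u\in\Z^d\setminus V_i$, $|u|\leq A_4$, let $Z_{i,u}$ be the union of those flats with direction $V_i+\R u$ which contain more than $R/A_4$ flats of $Z_i$. It is a $(j+1)$-cylinder of height at most $A_4$, and $v(Z_{i,u})\leq A_4v(Z_i)$. Form $Z_{i,u}^*$ with parameter $A_5$. The cylinders $Z_{i,u}^*$ satisfy the required bounds on height and total volume, provided $b_{j+1}$ is large.

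The remaining cylinder $Z_i^\circ:=Z_i\setminus\bigcup_uZ_{i,u}$ satisfies the hypothesis of Lemma \ref{cyl}~(ii) with parameter $A_3$. Hence
\begin{equation}\label{e2}
\sum_i|E_{R/A_3}(Z_i^\circ)|\leq\frac{A_2|\Gamma|}{A_3}\leq\frac{|\Gamma|}{3A}.
\end{equation}

3. Let $i\neq l$, which is possible only if $j\geq1$. Choose an integer vector $u\in V_l\setminus V_i$ with $|u|\leq A_2$. A line parallel to $u$ lies in a translate of $V_i+\R u$ and meets each flat of $Z_i^\circ$ at most once. So it contains at most $R/A_4$ points of $Z_i^\circ$.

Each flat of $Z_l^*$ is covered by at most $dA_2(3R)^{j-1}$ such lines. To see this, project to $j$ coordinates which are injective on $V_l$, and let $u'$ be the image of $u$. Each projected line has an integer point $z\in[-R,R]^j$ such that $z+u'$ is outside this cube, and there are at most $jA_2(3R)^{j-1}$ such points. By (\ref{e1}),
\begin{equation}\label{e3}
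\sum_{i\neq l}|Z_i^\circ\cap Z_l^*|\leq\frac{d\,3^dA_2^2}{A_4}\sum_lv(Z_l^*)\leq\frac{|\Gamma|}{3A}.
\end{equation}

4. Let $k\in\Sigma$ lie outside all the cylinders $Z_{i,u}^*$, outside $\Gamma_0^*$, and outside the sets counted in (\ref{e2}) and (\ref{e3}). Then for some $i$ we have $k\in Z_i^\circ\setminus E_{R/A_3}(Z_i^\circ)$, and $k\notin Z_l^*$ for $l\neq i$. So $k$ is $T$-separated from
$$
\Gamma_0\cup\bigcup_{l\neq i}Z_l\cup\bigcup_uZ_{i,u}\ \supset\ \Sigma\setminus Z_i^\circ,
\qquad T=\frac R{4A}+\frac{qR}{A_2^2}+\frac{(3A_4)^dR}{A_5}.
$$
Since $T+R/A_3\leq R/(2A)$, rule (\ref{r2}) gives $k\notin E_{R/(2A)}(\Sigma)$.

Thus at most $|\Gamma|/A$ points of $E_{R/(2A)}(\Sigma)$ lie outside the cylinders $Z_{i,u}^*$. Finally, $R/A_1+R/(2A)+T_0\leq R/A$, and so $E_{R/A}(\Gamma)\subset E_{R/(2A)}(\Sigma)$ by (\ref{r1}).
\end{proof}

\subsection{Proof of Main Lemma}

Set $\gamma:=1/(2nb_n)$, and let $|\Gamma|=\tau R^n$ with $R^{-n}\leq\tau\leq\sigma$. For small $\sigma$, the number $A:=\tau^{-\gamma}$ satisfies $2\leq A\leq R^{1/(2b_n)}$ and $A^{b_n}|\Gamma|<R^n$. But a non-empty $n$-cylinder has volume at least $R^n$. So no cylinders occur in Lemma \ref{ind} with $j=n$, and
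$$
|E_{\tau^\gamma R}(\Gamma)|\leq|\Gamma|/2 .
$$
Also $T_0\leq\sqrt R\leq\tau^\gamma R$, because $R\geq\sigma^{-1/n}$ is large. Apply the same argument to $E_{\tau^\gamma R}(\Gamma)$, and continue until the set is empty. By (\ref{r1}), $E_T(\Gamma)=\emptyset$ for
$$
T=2R\sum_{l\geq0}(2^{-l}\sigma)^\gamma .
$$
This is less than $\eps R$ when $\sigma$ is small. \qed

\subsection{End of the Proof}

1. Consider the images in $\T^d$ of the affine subspaces of codimension $n-1$. The closure of each is a coset of a subtorus of codimension less than $n$, and each such coset contains one of them. So an open set satisfies (G$_n$) if and only if it meets all these images.

The images are parametrized by a compact space, the product of $\T^d$ and a Grassmannian, and meeting a given open set is an open condition. Exhausting $U$ from inside, we find an open set $U'$ satisfying (G$_n$) and a number $0<\eta<1/4$ such that
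\begin{equation}\label{shrink}
K+[-\eta,\eta]^d\subset U,\qquad K:=\overline{U'} .
\end{equation}

2. The kernel
$$
\Psi_R(x):=\prod_{j=1}^d\cos^{2R}\pi x_j
$$
has frequencies in $Q_R$, and $\hat\Psi_R(0)\geq(3R)^{-d}$. The derivative of $\cos^l\pi x\,\sin^{2R-l}\pi x$ is a combination of two such products, with $l\pm1$ in place of $l$, whose coefficients have total modulus $2\pi R$. Therefore
$$
|(2\pi R)^{-l}\partial^\nu\Psi_R(x)|\leq\prod_j|\cos\pi x_j|^R,\qquad l=\nu_1+\dots+\nu_d\leq R .
$$
The right side is at most $e^{-\kappa R}$ outside $[-\eta,\eta]^d$, where $\kappa:=-\log\cos\pi\eta\in(0,1)$.

3. Let $\sup|P|=1$. Multiplying by a character, we may assume $|\hat P(0)|\geq1/N$. Take $\eps=\kappa/3$, $\sigma$ from the Main Lemma, and $R:=\lceil(N/\sigma)^{1/n}\rceil$. The Fourier coefficients $c$ of $P*\Psi_R$ are supported by at most $\sigma R^n$ points of $Q_R$. By Step 2, $[c]_{\eps R}\leq\sup_U|P|+e^{-3\eps R}$. The Main Lemma gives
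$$
N^{-1}(3R)^{-d}\leq|c(0)|\leq e^{\eps R}\big(\sup_U|P|+e^{-3\eps R}\big).
$$
Decreasing $\sigma$ if necessary, we have $2N(3R)^d\leq e^{\eps R}$ for all $N$. Hence $\sup_U|P|\geq e^{-2\eps R}$, which proves Theorem \ref{t4}. \qed

\section{Non-Uniqueness Sets}

In this section $w(t):=(1+|t|)^\alpha$, $\alpha\geq0$.

\subsection{From the Torus to the Line}

\begin{lemma}\label{line}
Let $\theta\in\R^d$ be independent, let $U\subset\T^d$ be an open set satisfying {\rm (G$_n$)}, and let $\Omega:=\{t\in\R:\theta t\in U\}$. If $\alpha>0$, assume (\ref{dio}). Then every exponential polynomial $P$ with $N$ terms satisfies
$$
\sup_\R|P|/w\leq e^{CN^{1/n}}\sup_\Omega|P|/w,\qquad C=C(\theta,U,\alpha).
$$
\end{lemma}

\begin{proof}
1. Let $\sup_\R|P|/w=1$ and $\sup_\Omega|P|/w=\delta$. Choose $t_0$ with $|P(t_0)|\geq w(t_0)/2$. Replace $P$ by $P(t_0+t)/w(t_0)$ and $U$ by $U-\theta t_0$; the constants below are the same for all translates of $U$. Now
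$$
|P(0)|\geq1/2,\qquad|P|\leq w\ \mbox{ on }\R,\qquad|P|\leq\delta w\ \mbox{ on }\Omega .
$$

2. Given $R\in\N$, let $L\geq1$ be the least number such that the points $k\cdot\theta$, $k\in Q_R$, are at mutual distances at least $2/L$. By assumption, $L^\alpha=e^{o(R)}$.

Fix a Schwartz function $\psi$ such that $\hat\psi$ is supported in $(-1,1)$ and $\sum_{j\in\Z}\hat\psi(x+j)=1$. For $P=\sum c_\lambda e^{2\pi i\lambda t}$, set
$$
a(x):=\frac1L\int_\R P(t)e^{-2\pi ixt}\psi(t/L)\,dt=\sum_\lambda c_\lambda\hat\psi(L(x-\lambda)).
$$
The sum $\sum_ja(j/L)$ equals $P(0)$ and has at most $2N$ non-zero terms. Multiplying $P$ by an exponential, we may assume $|a(0)|\geq1/(4N)$.

3. Consider the trigonometric polynomial on $\T^d$
$$
F(y):=\frac1L\int_\R P(t)\Psi_R(y-\theta t)\psi(t/L)\,dt=\sum_{k\in Q_R}\hat\Psi_R(k)\,a(k\cdot\theta)e^{2\pi ik\cdot y}.
$$
Each $\lambda$ contributes to at most one coefficient, so $F$ has at most $N$ terms. Let $U'$ be as in (\ref{shrink}). If $y\in U'$ and $t\notin\Omega$, then $\Psi_R(y-\theta t)\leq e^{-\kappa R}$. Hence $|F|\leq CL^\alpha(\delta+e^{-\kappa R})$ on $U'$. Theorem \ref{t4}, applied to $U'$, gives
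$$
1\leq4N(3R)^d\,e^{C_1N^{1/n}}\,CL^\alpha\,(\delta+e^{-\kappa R}).
$$
Take $R=\lceil C_2N^{1/n}\rceil$, with $C_2$ so large that the factor before the last bracket is at most $e^{\kappa R/2}/2$. Then $\delta\geq e^{-\kappa R/2}$.
\end{proof}

\subsection{Interpolation on a Discrete Set}

We pass from finite to infinite sets by the familiar method of successive corrections, cf. \cite{ou}, Sec.~5.2.

\begin{lemma}\label{glue}
Let $\La$ be discrete and $\Omega\subset\R$. Assume that for all large $r$, the exponential polynomials with frequencies in $\La\cap[-r,r]$ satisfy
\begin{equation}\label{hyp}
\sup_\R|P|/w\leq M(r)\sup_\Omega|P|/w,
\end{equation}
where $\log M(r)=o(r/\log^\gamma r)$ for some $\gamma>1$. Then for every $\lambda_0\in\La$ and $\delta>0$ there is $f\in Y_{\overline\Omega+[-\delta,\delta]}$ such that $w\hat f\in L^2(\R)$, $f(\lambda_0)\neq0$, and $f=0$ on $\La\setminus\{\lambda_0\}$.
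\end{lemma}

\begin{proof}
1. For $g(x)=\int e^{2\pi ixt}d\mu(t)$, set $\|g\|_w:=\int w\,d|\mu|$. This is a translation-invariant Banach algebra norm. {\it For every such $g$ and large $r$, there is an exponential polynomial $h$ with frequencies in $\Omega$ such that}
\begin{equation}\label{loc}
h=g\ \mbox{ on }\La\cap[-r,r],\qquad\|h\|_w\leq2M(r)\|g\|_w .
\end{equation}
Indeed, let $D$ be the absolutely convex hull of the vectors $(e^{2\pi i\lambda t}/w(t))_{\lambda\in\La\cap[-r,r]}$, $t\in\Omega$. By (\ref{hyp}) they span the whole finite-dimensional space, so $\overline D\subset2D$. Also
$$
\Big|\sum c_\lambda g(\lambda)\Big|=\Big|\int P\,d\mu\Big|\leq M(r)\|g\|_w\sup_\Omega|P|/w .
$$
By duality, the restriction of $g$ belongs to $M(r)\|g\|_w\overline D$.

2. The function $\omega(x):=|x|/\log^\gamma(e^\gamma+|x|)$ is subadditive and increases with $|x|$, while $\omega(x)/|x|$ decreases and $\int_1^\infty\omega(x)x^{-2}dx<\infty$. By Ingham's theorem \cite{I}, there is $\zeta_0\neq0$ with spectrum in $[-\delta/4,\delta/4]$ such that $|\zeta_0|\leq e^{-2\omega}$. Let $\zeta$ be the convolution of $|\zeta_0|^2$ with a smooth non-negative bump. Then $\zeta>0$, its spectrum lies in $[-\delta/2,\delta/2]$, and each of its derivatives is $O(e^{-4\omega})$.

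Fix a smooth partition of unity $\chi_j(x)=\chi(x-j)$, $j\in\Z$, with $\chi$ supported in $(-1,1)$. Then $\|\zeta\chi_j\|_w\leq Ce^{-3\omega(j)}$. Define
$$
\|g\|_*:=\sum_je^{\omega(j)}\|g\chi_j\|_w .
$$

3. Let $\|g\|_*<\infty$. Write $g_j:=g\chi_j$, $\zeta^{(j)}(x):=\zeta(x-j)$ and $r_j:=|j|+r_0$, where $r_0$ is a large integer. Since $\zeta$ is smooth and positive, $\|g_j/\zeta^{(j)}\|_w\leq C\|g_j\|_w$. Let $h_j$ be given by (\ref{loc}) for the function $g_j/\zeta^{(j)}$ and $r=2r_j$. Set
$$
f_j:=h_j\zeta^{(j)},\qquad u_j:=\sum_{|l-j|\geq r_j}f_j\chi_l .
$$
The function $\sum_{|l-j|<r_j}\chi_l$ equals $1$ on the support of $g_j$ and vanishes outside $[-2r_j,2r_j]$. Hence $f_j-u_j=g_j$ on all of $\La$. By subadditivity,
$$
\|u_j\|_*\leq CM(2r_j)\|g_j\|_w\sum_{|l-j|\geq r_j}e^{\omega(l)-3\omega(l-j)}\leq CM(2r_j)e^{-\omega(r_j)}\,e^{\omega(j)}\|g_j\|_w,
$$
with $C$ independent of $r_0$. Fix $r_0$ so large that $CM(2r_j)e^{-\omega(r_j)}\leq1/2$ for all $j$. Then also $\|f_j\|_w\leq C'e^{\omega(j)}\|g_j\|_w$. Summing over $j$, we obtain functions $f$ and $u$ such that $f$ has spectrum in $\overline\Omega+[-\delta/2,\delta/2]$ and
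$$
f=g+u\ \mbox{ on }\La,\qquad\|f\|_w\leq C'\|g\|_*,\qquad\|u\|_*\leq\|g\|_*/2 .
$$

4. Repeat Step 3 with $-u$ in place of $g$, and so on. The resulting series converges to a function $f$ with spectrum in the same set, such that $\|f\|_w<\infty$ and $f=g$ on $\La$. Take for $g$ a smooth bump equal to $1$ at $\lambda_0$ and vanishing on the rest of $\La$. Then $f\zeta$ has all the required properties.
\end{proof}

\subsection{Proofs of Theorems \ref{t1}--\ref{t3}}

To show that $\La$ is not a uniqueness set, we add a point $\lambda_0\notin\La$ to it and apply Lemma \ref{glue}.

\begin{proof}[Proof of Theorem \ref{t1} (ii)]
Every exponential polynomial has the form $P(t)=F(\theta t)$, where $\theta$ is independent and $F$ is a trigonometric polynomial on a torus. Since $\theta S$ is dense in this torus, $\sup_S|P|=\sup_\R|P|$. So Lemma \ref{glue} applies to every discrete set, with $\Omega=S$, $\alpha=0$, $M=1$ and $\delta<\eps$.
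\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $\theta\in\R^d$. If $d<n$, then $S+B=\R$ and there is nothing to prove. Let $d\geq n$. A subtorus of codimension $m$, $1\leq m<n$, is the kernel of a surjection $x\mapsto(k_1\cdot x,\dots,k_m\cdot x)$ onto $\T^m$. The vector $(k_1\cdot\theta,\dots,k_m\cdot\theta)$ is independent. Since the rank of $S$ exceeds $m$, the compact set $\overline{\theta S}$ is mapped onto $\T^m$. Hence the open set
$$
U:=\theta S+(-\eps/2,\eps/2)^d\supset\overline{\theta S}
$$
satisfies (G$_n$). The corresponding set $\Omega$ equals $S+B(\theta,\eps/2)$, so $\overline\Omega+[-\delta,\delta]\subset S+B$ for small $\delta$.

By Lemma \ref{line} and (\ref{sparse}), inequality (\ref{hyp}) holds with $\log M(r)=O(r/\log^{s/n}r)$. Here we take $\alpha=0$ for the space $Y_{S+B}$. It remains to apply Lemma \ref{glue} with $1<\gamma<s/n$.
\end{proof}

The same argument proves the lower bound in the Example. Take for $U$ the complement in $\T^n$ of a closed cube slightly larger than $[1-\delta,1]^n$. It satisfies (G$_n$), because a coset of positive dimension projects onto one of the coordinate circles. The upper bound follows from Theorem \ref{t1}.

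\begin{proof}[Proof of Theorem \ref{t3}]
The function $\varphi$ is a uniform limit of exponential polynomials. So for every $\eta>0$ there is a Bohr set $B$ such that $|\varphi(t+\tau)-\varphi(t)|<\eta$ for $t\in\R$, $\tau\in B$. If $\varphi=\Phi(\theta t)$, one can take $B=B(\theta,\eps)$.

If $\varphi(t_0)>c+\eta$, then $S$ misses $t_0+B$, and so $n(c)<\infty$. Monotonicity is clear. If $c$ is not a jump point, then for small $\eta$ the set $S':=\{\varphi\leq c-\eta\}$ is non-empty and has rank $n(c)$, and $S'+B\subset S$. Now apply Theorem \ref{t1}~(i) to $S$, and Theorem \ref{t2} to $S'$.
\end{proof}

\section{Remarks}

\subsection{A Multi-dimensional Fabry Theorem}

Theorem \ref{t4} also yields a gap theorem for multiple Fourier series.

\begin{theorem}\label{t5}
Let $U\subset\T^d$ be an open set satisfying {\rm (G$_n$)}. Suppose a distribution $F$ on $\T^d$ has $o(R^n)$ non-zero Fourier coefficients in $Q_R$. If $F$ is real-analytic on $U$, then it is real-analytic on $\T^d$.
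\end{theorem}

For $d=1$ this is a form of Fabry's gap theorem. For $n=d$ it implies that the support of a non-zero Fourier series with spectrum of density zero contains a whole straight line. When the support lies in a small cube, the coefficients are values of an entire function of small exponential type, and uniqueness theorems of this kind go back to Ronkin \cite{R} and Berndtsson \cite{B}.

\begin{proof}
Let $R:=|k|$ be large. The polynomial $P:=(Fe^{-2\pi ik\cdot y})*\Psi_R$ has $o(R^n)$ terms, and its constant term is $\hat F(k)\hat\Psi_R(0)$. By Theorem \ref{t4}, it suffices to show that $|P|\leq Ce^{-cR}$ on the set $U'$ from (\ref{shrink}), for then $\hat F$ decays exponentially.

Fix $\chi,\chi_1\in C_c^\infty(U)$ with values in $[0,1]$, such that $\chi_1=1$ on $K+[-\eta,\eta]^d$ and $\chi=1$ near the support of $\chi_1$. For $x\in U'$, the contribution of $(1-\chi)F$ to $P(x)$ is $O(R^Ce^{-\kappa R})$. In the integral containing $\chi F$, shift $y$ to $y-i\tau\chi_1(y)k/R$, with a small fixed $\tau>0$. Recall that $|\cos(u+iv)|^2=\cos^2u+\sinh^2v$. Where $\chi_1=1$, the exponential is at most $e^{-2\pi\tau R}$ and the kernel is at most $e^{C\tau^2R}$. Elsewhere the exponential is at most $1$ and the kernel is at most $e^{-\kappa R}$. This gives the required bound.
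\end{proof}

\subsection{Questions}

\noindent 1. A logarithmic factor separates the bounds in Theorems \ref{t1} and \ref{t2}. {\it What is the exact condition on $N_\La$?}

\medskip\noindent 2. At a jump point in Theorem \ref{t3}, the proof places the least order of growth between the left limit $n(c-0)$ and $n(c)$. {\it Can it fail to be an integer?}

\medskip\noindent 3. Theorem \ref{t1}~(ii) does not extend to Sobolev spaces. A H\"older function vanishing on a discrete set with spacing $e^{-|x|}$ decays exponentially, so a single spectral gap forces it to vanish. Smoothness therefore matters in this problem. {\it Is a Diophantine condition such as (\ref{dio}) necessary in the Sobolev part of Theorem \ref{t2}?}

\begin{thebibliography}{99}

\bibitem{B} B. Berndtsson, Zeros of analytic functions of several variables, Ark. Mat. 16 (1978), 251--262.

\bibitem{bflt} S. Bertolini, E. Florit-Simon, L. Liehr, M. A. Taylor, Universal completeness of exponentials, arXiv:2609.20805.

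\bibitem{BM} A. Beurling, P. Malliavin, On the closure of characters and the zeros of entire functions, Acta Math. 118 (1967), 79--93.

\bibitem{BG} E. Bombieri, W. Gubler, Heights in Diophantine Geometry, Cambridge Univ. Press, 2006.

\bibitem{FM} N. Fontes-Merz, A multidimensional version of Tur\'an's lemma, J. Approx. Theory 140 (2006), 27--30.

\bibitem{HB} D. R. Heath-Brown, The density of rational points on curves and surfaces, Ann. of Math. 155 (2002), 553--595.

\bibitem{I} A. E. Ingham, A note on Fourier transforms, J. London Math. Soc. 9 (1934), 29--32.

\bibitem{L} H. J. Landau, A sparse regular sequence of exponentials closed on large sets, Bull. Amer. Math. Soc. 70 (1964), 566--569.

\bibitem{MV} H. L. Montgomery, R. C. Vaughan, Multiplicative Number Theory I. Classical Theory, Cambridge Univ. Press, 2007.

\bibitem{N} F. L. Nazarov, Local estimates for exponential polynomials and their applications to inequalities of the uncertainty principle type, Algebra i Analiz 5 (1993), no. 4, 3--66.

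\bibitem{NW} Z. Nie, A. Y. Wang, Hilbert functions and the finite degree Zariski closure in finite field combinatorial geometry, J. Combin. Theory Ser. A 134 (2015), 196--220.

\bibitem{book} A. Olevskii, A. Ulanovskii, Functions with Disconnected Spectrum: Sampling, Interpolation, Translates, Univ. Lecture Series 65, Amer. Math. Soc., 2016.

\bibitem{ou} A. Olevskii, A. Ulanovskii, Discrete uniqueness sets for functions with spectral gaps, Sb. Math. 208 (2017), 863--877; arXiv:1609.04571.

\bibitem{R} L. I. Ronkin, On discrete sets of uniqueness for entire functions of several variables of exponential type, Dokl. Akad. Nauk SSSR 218 (1974), 764--767.

\bibitem{T} P. Tur\'an, On a New Method of Analysis and Its Applications, Wiley, 1984.

\end{thebibliography}

\end{document}
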